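\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\oh}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Mukai pairs of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an ample vector bundle on a complex Fano $n$-fold $X$ with $c_1(E)=c_1(X)$. Mukai proposed the study of such pairs in 1988, and they have been classified when the rank of $E$ is at least $n-2$. We prove that if the rank is greater than $n/2+1$, then $E$ is a direct sum of line bundles or the tangent bundle of $\PP^n$. The bound is optimal in every dimension $n\geq 3$.
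\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\mathbb{C}$. A \emph{Mukai pair} of dimension $n$ and rank $r$ consists of a Fano $n$-fold $X$ and an ample vector bundle $E$ of rank $r$ on $X$ with $c_1(E)=c_1(X)$. A Fano manifold of index at least $r$ gives such a pair, with $E$ a direct sum of line bundles. The pair $(\PP^n,T_{\PP^n})$ is the basic example which does not arise in this way. Mukai \cite{Mu} introduced these pairs, and the problem since then has been to classify those of large rank. They also occur in adjunction theory and in the study of simple $K$-equivalences (cf. \cite{Ka3}).

The rank is at most $n+1$, and the classification has advanced one rank at a time. The ranks $n+1$ and $n$ are treated by Ye--Zhang, Peternell and Fujita (cf. \cite{YZ,Pe1,Pe2,Fu}). In particular, the Mukai pairs of rank $n$ are
\begin{equation}\label{rank n}
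(\PP^n,T_{\PP^n}),\qquad (\PP^n,\oh(2)\oplus\oh(1)^{\oplus n-1}),\qquad (Q^n,\oh(1)^{\oplus n}).
\end{equation}
The rank $n-1$ is treated in \cite{Wi0,PSW}. Kanemitsu \cite{Ka1} classifies the pairs of rank $n-2$ for $n\geq 5$, and the case $n=4$ is settled in \cite{NO,Ka2}. As far as we know, no classification in rank $n-3$ or lower has been obtained in high dimension. In arbitrary rank, a criterion of Andreatta and Wi\'sniewski (Proposition \ref{AW} below) splits $E$ when its restrictions to the minimal rational curves are all $\oh(1)^{\oplus r}$. In general, however, $E$ is not known beforehand to be uniform.

We treat all the ranks greater than $n/2+1$ at once.

\begin{theorem}\label{main}
$(1)$ Let $X$ be a projective manifold of dimension $n$, and let $E$ be an ample vector bundle of rank $r$ on $X$ such that $-(K_X+\det E)$ is nef. If $r>n/2+1$, then $E$ is a direct sum of line bundles or $(X,E)\cong(\PP^n,T_{\PP^n})$.

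\smallskip
$(2)$ The Mukai pairs of dimension $n$ and rank $r>n/2+1$ are exactly $(\PP^n,T_{\PP^n})$, where $r=n\geq3$, and the pairs
$$\big(X,\ \oh_X(b_1)\oplus\cdots\oplus\oh_X(b_r)\big),$$
where $X$ is a Fano $n$-fold whose Picard group is generated by an ample line bundle $\oh_X(1)$, and $b_1,\dots,b_r$ are positive integers whose sum is the index of $X$.

\smallskip
$(3)$ For every $n\geq 3$, there is a Mukai pair $(X,E)$ of dimension $n$ and rank $\lfloor n/2\rfloor+1$ such that $X\not\cong\PP^n$ and $E$ is not a direct sum of line bundles.
\end{theorem}

The ranks $n/2+1<r\leq n-3$ are not covered by the earlier classifications. As an illustration, Table \ref{table} lists the Mukai pairs of rank $n-3$ for $n\geq 9$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
$X$ & index & the $b_i$ different from $1$\\
\hline
$\PP^n$ & $n+1$ & $(5),\ (4,2),\ (3,3),\ (3,2,2),\ (2,2,2,2)$\\
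\hline
$Q^n$ & $n$ & $(4),\ (3,2),\ (2,2,2)$\\
\hline
del Pezzo manifold & $n-1$ & $(3),\ (2,2)$\\
\hline
Mukai manifold & $n-2$ & $(2)$\\
\hline
Fano manifold of coindex four & $n-3$ & none\\
\hline
\end{tabular}
\medskip
\caption{}\label{table}
\end{table}

The proof has three ingredients.

\smallskip
$(1)$ Suppose that $X$ has Picard number one and an unsplit covering family of rational curves of anticanonical degree $\iota$. We show that $X$ has the rational cohomology of $\PP^n$ in degrees less than $2\iota-n$. This is an analogue of Barth's theorem \cite{Ba}, and it needs no projective embedding of $X$ or of its family of curves through a point. The argument adapts the diagonal method of Deligne and Fulton--Lazarsfeld (cf. \cite[Section 9]{FL}). It also moves cohomology classes along chains of rational curves by divided differences. Jiang and Li \cite[Section 2]{JL} use the latter device for families in which every member is free.

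\smallskip
$(2)$ By $(1)$, the Chern classes of $E$ in low degrees are multiples of powers of $c_1(X)$. We encode them in a polynomial in the two tautological classes of the universal family, as is done for uniform bundles in \cite{EHS}. Chains of two curves impose a functional equation on this polynomial. Solving it, we find that $E$ has the Chern classes of a split bundle or of $T_{\PP^n}$.

\smallskip
$(3)$ We pass from Chern classes to an actual splitting through the second extremal contraction of $\PP(E)$. This contraction is the main tool in \cite{PSW,Ka1}, and in the work \cite{APW,MOS} on Fano bundles of rank two. Here the hard Lefschetz theorem forces one of its fibres to dominate $X$.

\smallskip
Sections 2 and 3 carry out $(1)$ and $(2)$. Section 4 carries out $(3)$, proves Theorem \ref{main} and gives an application to zero loci with trivial canonical class.

\medskip
\textbf{Notations:} Varieties are irreducible, and cohomology has rational coefficients. Pull-back maps are often omitted. We write $\PP(E)$ for the bundle of one-dimensional quotients, and $E\langle\delta\rangle$ for the twist of $E$ by a $\QQ$-divisor class $\delta$ (cf. \cite[Sections 6.2 and 8.1]{La}). A bundle \emph{splits} if it is a direct sum of line bundles.

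Until Section \ref{classification}, $X$ is a Fano manifold of dimension $n\geq2$ and Picard number one, with a fixed unsplit covering family of rational curves
\[
\begin{tikzcd}
\mathcal{U}\arrow[r,"q"]\arrow[d,"p"']& \mathcal{M}\\
X.
\end{tikzcd}
\]
Thus $\mathcal{M}$ is a proper irreducible component of $\mathrm{RatCurves}^n(X)$, the map $q$ is the universal $\PP^1$-fibration, and $p$ is surjective. The curves parametrised by $\mathcal M$ are called \emph{members}. We denote their anticanonical degree by $\iota$ and set
$$H=\frac{1}{\iota}\,c_1(X)\in H^2(X),\qquad d=2\iota-2-n.$$
The class $H$ has degree one on the members. We do not assume that it is integral.

\section{Cohomology of Fano manifolds in low degrees}

\subsection{Chains of rational curves}

Let $T$ be a smooth projective variety with a morphism $T\to\mathcal U$. Then $\widehat T=T\times_{\mathcal M}\mathcal U$ is a $\PP^1$-bundle over $T$ with a section $\sigma$. It has two maps $y,z:\widehat T\to X$, the marked point and the moving point. The map $y$ factors through $T$, and $y=z$ on $\sigma$. We call $\widehat T$ a \emph{step}. For a class or a bundle $a$ on $X$, we write $a_y$ and $a_z$ for its two pull-backs.

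The $H^\bullet(T)$-module $H^\bullet(\widehat T)$ is free with basis $1$, $H_z-H_y$. Restricting to $\sigma$, we see that for each $a\in H^j(X)$ there is a unique $\partial a\in H^{j-2}(T)$ such that
\begin{equation}\label{difference}
a_z-a_y=\partial a\cdot(H_z-H_y).
\end{equation}

Let $X^\circ\subset X$ be a dense open set which meets only free members. Over $X^\circ$, the map $p$ is smooth of relative dimension $\iota-2$ (cf. \cite[II.3]{Ko}). Fix a general point $x\in X^\circ$. We define smooth projective varieties $C_m$, with maps $z_m:C_m\to X$ whose images contain $x$, as follows. Let $C_0=\{x\}$. Given $C_m$, choose a component of $z_m^{-1}(X^\circ)\times_X\mathcal U$, and let $T_m$ be a resolution of its closure in $C_m\times_X\mathcal U$. Put $C_{m+1}=\widehat T_m$ and $z_{m+1}=z$.

The projection $C_{m+1}\to C_m$ is surjective of relative dimension $\iota-1$, and the marked point of the step $C_{m+1}$ is $z_m$. For $T_0$ we simply take a connected component $L$ of the smooth fibre $p^{-1}(x)$.

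\begin{lemma}\label{chains}
$(1)$ The components can be chosen so that $z_m$ is surjective for some $m$.

$(2)$ The map $z_1:C_1=\widehat L\to X$ contracts $\sigma$ to $x$ and is quasi-finite on $\widehat L\setminus\sigma$.

$(3)$ For $m\geq1$, let $V_m\subset X\times X$ be the image of $C_{m+1}$ under $(z_m,z_{m+1})$, and let $Y_m\subset X$ be its image under $z_{m+1}$. Then $\dim V_m-\dim Y_m\geq d$.
\end{lemma}

\begin{proof}
$(1)$ We apply \cite[IV.4.13, IV.4.14]{Ko} to the open family $p^{-1}(X^\circ)$. As $X$ has Picard number one, a general point is joined to $x$ by a chain of members whose consecutive meeting points lie in $X^\circ$. The chains of this kind of length $m$ are parametrised by a tower of smooth morphisms, and each component of the tower is birational to some choice of $C_m$. One of these components dominates $X$.

$(2)$ By bend and break, only finitely many members pass through two given distinct points. By \cite[Theorem 3.3]{Ke}, only finitely many members are singular at $x$. These two facts give the finiteness of the fibres over $X\setminus\{x\}$ and over $x$, respectively.

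$(3)$ At a general point $c\in C_{m+1}$ we have $z_{m-1}\neq z_m\neq z_{m+1}$. So $C_{m+1}\to C_{m-1}\times V_m$ is quasi-finite near $c$, again by bend and break. The fibre of $C_{m+1}\to C_{m-1}\times Y_m$ has dimension at least $2(\iota-1)-n=d$ at $c$. Near $c$, it maps quasi-finitely to a general fibre of $V_m\to Y_m$.
\end{proof}

From now on the $C_m$ are chosen as in Lemma \ref{chains}, $(1)$. Then a class on $X$ vanishes as soon as its pull-backs by all the $z_m$ vanish.

\subsection{Two consequences of the decomposition theorem}

For a variety $V$, let $IC_V$ be the perverse intersection complex, so that $IH^i(V)=\HH^{i-\dim V}(V,IC_V)$. We use the decomposition theorem and the relative hard Lefschetz theorem \cite[6.2.5, 6.2.10]{BBD}.

Let $g:W\to V$ be a surjective morphism of projective varieties. By the decomposition theorem,
\begin{equation}\label{summand}
Rg_*IC_W[-\dim W]\cong IC_V[-\dim V]\oplus R
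\end{equation}
for some complex $R$. Since $IH^0(W)=IH^0(V)=\QQ$, we have $\HH^0(V,R)=0$. So the natural map from $\QQ_V$ to the left side factors through the first summand. In particular, $IH^\bullet(V)$ is a direct summand of the $H^\bullet(V)$-module $IH^\bullet(W)$, it contains $1$, and this is compatible with restriction to open subsets of $V$.

\begin{lemma}\label{absolute}
Let $f:V\to Y$ be a morphism of projective varieties which is finite over an open set $Y^\circ\subset Y$. Let $D$ be the pull-back of an ample class on $Y$. Suppose that $t\in H^i(V)$ satisfies $D^kt=0$, where $i+k\leq\dim V$. Then for every resolution $\widetilde V\to V$, the class $t$ vanishes on the preimage of $Y^\circ$ in $\widetilde V$.
\end{lemma}

\begin{proof}
Write $Rf_*IC_V=P\oplus K$ with $P={}^p\mathcal H^0(Rf_*IC_V)$. Since finite direct images are perverse exact, $K$ is zero on $Y^\circ$. By hard Lefschetz, $D^{\dim V-i}$ is injective on $\HH^{i-\dim V}(Y,P)$, and hence so is $D^k$. Thus the image of $t$ in $IH^i(V)$ has no component along $P$, and it vanishes in $IH^i(f^{-1}(Y^\circ))$. Now apply \eqref{summand} to $\widetilde V\to V$.
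\end{proof}

\begin{lemma}\label{relative}
Let $f:V\to Y$ be a surjective morphism of projective varieties, and let $\delta=\dim V-\dim Y$. Let $\eta\in H^2(V)$ be an $f$-ample class, let $b\in H^2(Y)$, and let $a\in H^j(Y)$ with $j\leq\delta+1$. If
$$a=(\eta-b)\,w\quad\text{in }IH^j(V)$$
for some $w\in IH^{j-2}(V)$, then $a=0$ in $IH^j(V)$.
\end{lemma}

\begin{proof}
Put $P_k={}^p\mathcal H^k(Rf_*IC_V)$, and let $\mathcal F_\bullet$ be the perverse filtration of $IH^\bullet(V)$. In degree $i$ we have
$$\mathcal F_k/\mathcal F_{k-1}=\HH^{i-\dim V-k}(Y,P_k).$$
The class $b$ preserves each $\mathcal F_k$. The class $\eta$ maps $\mathcal F_k$ to $\mathcal F_{k+2}$, and acts on the graded pieces through morphisms $\eta:P_k\to P_{k+2}$. By relative hard Lefschetz, these are split injections for $k<0$.

Assume that $a\neq0$ in $IH^j(V)$. By \eqref{summand}, $IC_Y$ is a direct summand of $P_{-\delta}$, the class $a$ lies in $\mathcal F_{-\delta}$, and its image in $\mathcal F_{-\delta}/\mathcal F_{-\delta-1}$ has a nonzero component along $IC_Y$.

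Let $k$ be the integer with $w\in\mathcal F_k\setminus\mathcal F_{k-1}$. A perverse sheaf on $Y$ has no hypercohomology in degrees below $-\dim Y$, so $k\leq j-2-\delta<0$. Hence $(\eta-b)w$ lies in $\mathcal F_{k+2}\setminus\mathcal F_{k+1}$. It follows that $k=-\delta-2$, and that the composition
$$P_{-\delta-2}\xrightarrow{\ \eta\ }P_{-\delta}\longrightarrow IC_Y$$
is nonzero. But $P_{-\delta-2}$ vanishes on a dense open subset of $Y$, because $Rf_*IC_V$ has no cohomology sheaves in degrees below $-\dim V$. As $IC_Y$ is simple with support $Y$, this is a contradiction.
\end{proof}

\subsection{A theorem of Barth type}

We first study classes on the curves through $x$.

\begin{proposition}\label{first step}
Let $a\in H^j(X)$ with $2\leq j\leq d+1$. On $C_1=\widehat L$, the class $a_z$ is a multiple of $H_z^{j/2}$ if $j$ is even, and it is zero if $j$ is odd.
\end{proposition}

\begin{proof}
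Let $h\in H^2(L)$ be the first Chern class of the conormal bundle of $\sigma$. Since $H_z$ vanishes on $\sigma$, we have $H_z=\sigma+h$ and $hH_z=H_z^2$. By \eqref{difference}, we can write
$$a_z=\beta H_z^k,\qquad \beta\in H^i(L),\quad i=j-2k,$$
with $k=1$. It suffices to prove that, in any such expression with $k\geq 1$ and $i>0$, the class $\beta$ is divisible by $h$. Indeed, we may then increase $k$ until $i=0$ or $\beta=0$.

Let $\widehat L\to\Gamma\to X$ be the Stein factorisation of $z$. By Lemma \ref{chains}, $(2)$, the first map contracts $\sigma$ to a point $o$ and is an isomorphism elsewhere. Put
$$G=(\Gamma\setminus\{o\})\times(\Gamma\setminus\{o\}),\qquad B=\Gamma\times_X\Gamma.$$
The open set $G\subset\Gamma\times\Gamma$ is smooth of dimension $2\iota-2$ and maps to $L\times L$. The closed set $B\subset\Gamma\times\Gamma$ is finite over $X$ and is locally defined by $n$ equations. Consider
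$$t=\beta\otimes1-1\otimes\beta\in H^i(L\times L).$$
Let $A\subset X$ be a general very ample divisor. It does not contain $x$, so its preimage $B_A\subset B$ lies in $G$.

\smallskip
\emph{The class $t$ vanishes on $B_A$.} Take an irreducible component of the part of $B$ over $X\setminus\{x\}$, and let $V$ be its closure in $\widehat L\times\widehat L$. Then $\dim V\geq 2\iota-2-n=d$. The two maps $V\to X$ agree, and they are finite over $X\setminus\{x\}$. The two pull-backs of $a$ to $V$ are therefore equal, which gives $tH^k=0$ on $V$. Moreover $i+k=j-k\leq d$. By Lemma \ref{absolute}, $t$ vanishes on the part of a resolution $\widetilde V$ over $X\setminus\{x\}$.

In particular, $t$ vanishes on the preimage of $A$ in $\widetilde V$, which is smooth by Bertini's theorem. As $V$ varies, these preimages cover $B_A$. Now we use \cite[Proposition 8.2.7]{De}: a class on a smooth variety vanishes on a proper scheme mapping to it, provided that it vanishes on a smooth proper cover of that scheme. Hence $t=0$ in $H^i(B_A)$.

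\smallskip
\emph{The class $\beta$ is divisible by $h$.} Let $\nu:G\to\Gamma\times\Gamma$ be the inclusion, and put $K=(R\nu_*\QQ)|_B$. The complex $R\nu_*\QQ[2\iota-2]$ lies in ${}^pD^{\geq0}$. Restriction to the zero set of one function lowers the perverse degree by at most one \cite[4.1.10]{BBD}. So $K[d]$ lies in ${}^pD^{\geq0}(B)$. Since $B\setminus B_A$ is affine and $i\leq j-2<d$, Artin's vanishing theorem \cite[4.1.2]{BBD} gives $\HH^i_c(B\setminus B_A,K)=0$. Thus the restriction
$$\HH^i(B,K)\longrightarrow\HH^i(B_A,K)=H^i(B_A)$$
is injective.

We regard $t$ as an element of $H^i(G)=\HH^i(\Gamma\times\Gamma,R\nu_*\QQ)$. We have shown that it vanishes in $\HH^i(B,K)$. So it vanishes in the stalk of $R^i\nu_*\QQ$ at the point $(o,o)\in B$. This stalk is $H^i(S\times S)$, where $S\to L$ is the circle bundle of the normal bundle of $\sigma$. As $i>0$, the K\"unneth formula shows that $\beta$ vanishes on $S$. By the Gysin sequence, $\beta$ lies in $hH^{i-2}(L)$.
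\end{proof}

\begin{theorem}\label{barth}
Let $0\leq j<2\iota-n$. Then $H^j(X)=\QQ\cdot H^{j/2}$ if $j$ is even, and $H^j(X)=0$ if $j$ is odd.
\end{theorem}

\begin{proof}
Since $X$ is Fano, we may assume $2\leq j\leq d+1$. Let $a\in H^j(X)$. By Proposition \ref{first step}, after subtracting a multiple of $H^{j/2}$ when $j$ is even, we have $z_1^*a=0$. It remains to prove that $z_m^*a=0$ for all $m$.

Assume that $z_m^*a=0$ for some $m\geq1$. On the step $C_{m+1}$, formula \eqref{difference} reads $a_z=\partial a\cdot(H_z-H_y)$. The classes $a_z$, $H_z$ and $H_y$ come from $V_m$. Projecting to the summand $IH^\bullet(V_m)$ of $H^\bullet(C_{m+1})$ given by \eqref{summand}, we get
$$a_z=(H_y-H_z)\,w\quad\text{with }w\in IH^{j-2}(V_m).$$
Here $a_z$ and $H_z$ come from $Y_m$, and $H_y$ is relatively ample for $V_m\to Y_m$. By Lemma \ref{chains}, $(3)$, the relative dimension is at least $d\geq j-1$. So Lemma \ref{relative} gives $a_z=0$ in $IH^j(V_m)$, and hence in $H^j(C_{m+1})$.
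\end{proof}

\section{Chern classes of ample bundles of large rank}

In this section, $E$ is an ample bundle of rank $r>n/2+1$ on $X$ such that $-(K_X+\det E)$ is nef. We put
$$F=E\langle-H\rangle,\qquad c_1(F)=lH.$$
The degree of $E$ on a member is $r+l$, so $l$ is an integer with $0\leq l\leq\iota-r$. We assume that $l\geq1$. Since $2r\geq n+3$, we have
\begin{equation}\label{numerics}
d\geq 2l+1,\qquad \dim C_1=\iota-1\geq r+l-1\geq l+1.
\end{equation}
Throughout the section, a class in $H^{2j}$ is said to have degree $j$. By Theorem \ref{barth} and \eqref{numerics}, there is a polynomial $\varphi_0(t)=r+lt+\cdots\in\QQ[t]$ such that
\begin{equation}\label{low}
\ch(F)=\varphi_0(H)\quad\text{in degrees at most }l+1.
\end{equation}
Our goal is to determine all of $\ch(F)$.

For a power series $\varphi(t)$, we define the symmetric power series
$$\Delta\varphi(u,v)=\frac{\varphi(v)-\varphi(u)}{e^v-e^u}.$$
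Its terms of degree at most $l$ depend only on the terms of $\varphi$ of degree at most $l+1$.

We say that a series in $\QQ[[u,v]]$ \emph{has rank $l$} if it equals $\sum_{i=1}^le^{w_i}$, where $w_1,\dots,w_l$ are the roots in $w$ of a homogeneous polynomial $\chi(w,u,v)\in\QQ[w,u,v]$ of degree $l$ which is monic in $w$. By Newton's formulas, there is exactly one series of rank $l$ with prescribed terms in degrees $1,\dots,l$. Let $\Xi(u,v)$ be the series of rank $l$ which agrees with $\Delta\varphi_0$ in degrees at most $l$, and let $\chi$ be its polynomial. By uniqueness, $\Xi$ is symmetric in $u$ and $v$.

\begin{lemma}\label{step formula}
On every step $\widehat T$ we have
$$\ch(F)_z-\ch(F)_y=\Xi(H_y,H_z)\,(e^{H_z}-e^{H_y}).$$
\end{lemma}

\begin{proof}
Let $\pi:\widehat T\to T$ be the projection. The classes $u=H_y$ and $v=H_z-\sigma$ come from $T$, and the normal bundle $N$ of $\sigma$ has first Chern class $u-v$. Since $(H_z-H_y)\sigma=0$, we have
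\begin{equation}\label{substitute}
v\,(H_z-H_y)=H_z\,(H_z-H_y).
\end{equation}
As $E$ is ample, the summands of $E_z(-2\sigma)$ on each fibre of $\pi$ have degree at least $-1$. So $R^1\pi_*E_z(-2\sigma)=0$, and $\mathcal G=\pi_*E_z(-2\sigma)$ is a vector bundle of rank $l$.

The Grothendieck group $K(\widehat T)$ is free over $K(T)$ with basis $1$, $[\oh(\sigma)]-[N]$. In this basis,
$$[E_z(-\sigma)]=[E_y\otimes N^{-1}]+[\mathcal G]\cdot\big([\oh(\sigma)]-[N]\big).$$
Indeed, the first coefficient is found by restricting to $\sigma$, and the second by twisting with $\oh(-\sigma)$ and applying $R\pi_*$. Taking Chern characters and multiplying by $e^{-v}$, we obtain
\begin{equation}\label{K formula}
\ch(F)_z-\ch(F)_y=\ch(\mathcal G\langle-2v\rangle)\,(e^{H_z}-e^{H_y}).
\end{equation}

By \eqref{low} and \eqref{substitute}, the left side agrees with $\Delta\varphi_0(u,v)(e^{H_z}-e^{H_y})$ in degrees at most $l+1$. By \eqref{substitute} again, $e^{H_z}-e^{H_y}$ is the product of the basis element $H_z-H_y$ and a unit of $H^\bullet(T)$. Hence $\ch(\mathcal G\langle-2v\rangle)$ agrees with $\Delta\varphi_0(u,v)$ in degrees at most $l$. Since $\mathcal G$ has rank $l$, Newton's formulas give $\ch(\mathcal G\langle-2v\rangle)=\Xi(u,v)$ in all degrees. The lemma follows from \eqref{K formula} and \eqref{substitute}.
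\end{proof}

Let $\lambda_1,\dots,\lambda_l\in\mathbb C$ be the roots of $\chi_0(s)=\chi(s,1,0)$. We set
$$g(t)=\Xi(t,0)=\Xi(0,t)=\sum_{i=1}^le^{\lambda_it},\qquad g_1(t)=\frac{\partial\Xi}{\partial v}(t,0),\qquad\varphi(t)=r+g(t)(e^t-1).$$
On $C_1$ the marked point is constant, so Lemma \ref{step formula} gives
\begin{equation}\label{on C1}
\ch(F)_z=\varphi(H_z)\quad\text{on }C_1.
\end{equation}
By Lemma \ref{chains}, $(2)$, we have $H_z^{\iota-1}\neq0$ on $C_1$. In view of \eqref{numerics}, the series $\varphi$ and $\varphi_0$ agree in degrees at most $l+1$.

Chains of length two give the following functional equation.

\begin{lemma}\label{functional}
The function $g_1$ is a combination of the $e^{\lambda_it}$ with polynomial coefficients, and
\begin{equation}\label{equation}
g_1(t)\,e^t+l=g_1(t)+g(t).
\end{equation}
\end{lemma}

\begin{proof}
Integrating over a large circle, and then integrating by parts, we have
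$$\Xi=\frac1{2\pi\sqrt{-1}}\oint e^w\,\frac{\partial_w\chi}{\chi}\,dw,\qquad\frac{\partial\Xi}{\partial v}=-\frac1{2\pi\sqrt{-1}}\oint e^w\,\frac{\partial_v\chi}{\chi}\,dw.$$
Put $(u,v)=(t,0)$ and $w=ts$. As $\chi$ is homogeneous,
$$g_1(t)=-\frac1{2\pi\sqrt{-1}}\oint e^{ts}\,\frac{(\partial_v\chi)(s,1,0)}{\chi_0(s)}\,ds.$$
So the differential operator $\chi_0(\partial_t)$ kills $g_1$, which proves the first assertion. It also kills $g$. Therefore the function
$$\Phi(t)=g_1(t)(1-e^t)+g(t)-l$$
is killed by the operator $\partial_t\,\chi_0(\partial_t)\,\chi_0(\partial_t-1)$, which has constant coefficients and order $2l+1$. To prove that $\Phi=0$, it suffices to show that its Taylor coefficients $\Phi_k$ vanish for $k\leq 2l$. Clearly $\Phi_0=0$.

On $C_2$ we have $y=z_1$ and $z=z_2$. By \eqref{on C1} and Lemma \ref{step formula},
\begin{equation}\label{on C2}
\ch(F)_z=\varphi(H_y)+\Xi(H_y,H_z)(e^{H_z}-e^{H_y})\equiv r+\big(l+\Phi(H_y)\big)H_z\pmod{H_z^2}.
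\end{equation}
Let $m\geq1$ be the dimension of the image $Y_1$ of $z$. Then $H_z^{m+1}=0$, and $\ch_{k+1}(F)_zH_z^{m-1}=0$ for $k\geq1$. Multiplying the part of degree $k+1$ of \eqref{on C2} by $H_z^{m-1}$, we get
$$\Phi_k\,H_y^kH_z^m=0\qquad(k\geq1).$$
By Lemma \ref{chains}, $(3)$, the general fibre of $V_1\to Y_1$ has dimension at least $d$, and $H_y$ is ample on it. So $H_y^kH_z^m\neq0$ on $C_2$ for $k\leq d$. Since $d>2l$, the lemma follows.
\end{proof}

\begin{proposition}\label{numerical splitting}
One of the following holds.
\begin{itemize}
\item[(a)] There are positive integers $b_1,\dots,b_r$ such that $c(E)=\prod_{i=1}^r(1+b_iH)$.
\item[(b)] The pair $(X,E)$ is a Mukai pair of rank $n$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{on C1}, the total Chern class of $F$ on $C_1$ is $R(H_z)$, where
$$R(t)=\prod_{i=1}^l\frac{1+(\lambda_i+1)t}{1+\lambda_it}.$$
Since $F$ has rank $r$ and $H_z^{\iota-1}\neq0$,
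\begin{equation}\label{gap}
\text{the coefficient of $t^j$ in $R(t)$ is zero for }r<j\leq\iota-1.
\end{equation}
Let $\Lambda=\{\lambda_1,\dots,\lambda_l\}$. We distinguish two cases.

\smallskip
\textbf{Case I}: $0\in\Lambda$, or $\Lambda$ meets $\Lambda+1$.

One factor of the denominator of $R$ is trivial or cancels. So $R=A/B$ for polynomials with $\deg A\leq l$ and $\deg B\leq l-1$. By \eqref{numerics} and \eqref{gap}, $R$ is congruent modulo $t^{r+l}$ to a polynomial $R_0$ of degree at most $r$. Then $A-BR_0$ has degree less than $r+l$ and is divisible by $t^{r+l}$. Hence $R=R_0$ is a polynomial.

Let $n_\mu$ be the number of indices $i$ with $\lambda_i=\mu$. For $\mu\neq0$, the exponent of $1+\mu t$ in $R$ is $n_{\mu-1}-n_\mu$, so $n_{\mu-1}\geq n_\mu$. As $\Lambda$ is finite, every $\lambda_i$ is a nonnegative integer. Thus $R=\prod_{i=1}^k(1+a_it)$ with positive integers $a_i$, where $k\leq r$ and $\sum a_i=l$. It follows that
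$$\varphi(t)=r-k+\sum_{i=1}^ke^{a_it},\qquad\Delta\varphi(u,v)=\sum_{i=1}^k\ \sum_{\alpha=0}^{a_i-1}e^{\alpha u+(a_i-1-\alpha)v}.$$

\smallskip
\textbf{Case II}: $\Lambda$ is disjoint from $(\Lambda+1)\cup\{0\}$.

The exponents on the left side of \eqref{equation} lie in $(\Lambda+1)\cup\{0\}$, and those on the right side lie in $\Lambda$. So both sides vanish, and $g(t)=-g_1(t)=le^{-t}$. Then $R(t)=(1-t)^{-l}$ has no zero coefficient, and \eqref{gap} gives $\iota\leq r+1$. Hence $l=1$, $\iota=r+1$ and
$$\varphi(t)=r+1-e^{-t},\qquad\Delta\varphi(u,v)=e^{-u-v}.$$

\smallskip
In both cases $\Delta\varphi$ has rank $l$. It agrees with $\Delta\varphi_0$ in degrees at most $l$, so $\Xi=\Delta\varphi$. By Lemma \ref{step formula}, the class $a=\ch(F)-\varphi(H)$ satisfies $a_z=a_y$ on every step. Since $z_0^*a=0$, we get $z_m^*a=0$ for all $m$. Therefore $\ch(F)=\varphi(H)$ on $X$.

In Case I this gives (a). In Case II it gives $c(E)=(1+H)^{r+1}$, and in particular $c_1(E)=c_1(X)$. The vanishing of $c_{r+1}(E)$ implies $r\geq n$. On the other hand, $r=\iota-1\leq n$ by Lemma \ref{chains}, $(2)$. So (b) holds.
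\end{proof}

\section{Classification of Mukai pairs of large rank}

\subsection{Bundles with the Chern classes of a split bundle}

We recall the criterion of Andreatta and Wi\'sniewski, for $X$ and $\mathcal M$ as in the Notations.

\begin{proposition}[{\cite[Proposition 1.2]{AW}}]\label{AW}
Let $Q$ be a vector bundle of rank $m$ on $X$. Suppose that there is an integer $a$ such that the pull-back of $Q$ to the normalisation of every member is $\oh(a)^{\oplus m}$. Then $Q\cong\mathcal L^{\oplus m}$ for a line bundle $\mathcal L$.
\end{proposition}

The next proposition needs no lower bound on the rank.

\begin{proposition}\label{splitting}
Let $E$ be an ample bundle of rank $r\leq n$ on $X$ such that $-(K_X+\det E)$ is nef. If $c(E)=\prod_{i=1}^r(1+b_iH)$ with $b_i\in\QQ$, then $E$ splits.
\end{proposition}

\begin{proof}
We use induction on $r$ and may assume $r\geq2$. Let $\pi:P=\PP(E)\to X$ be the projection, and let $\xi$ be the tautological class. Since $-K_P=r\xi-(K_X+\det E)$, the manifold $P$ is Fano of Picard number two, and its second extremal ray has length at least $r$. Let $\psi:P\to Y$ be the contraction of this ray. There is a rational number $\tau>0$ such that
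$$D=\xi-\tau H$$
is the pull-back of an ample class on $Y$. The map $\pi$ is finite on the fibres of $\psi$, so $H$ is ample on them.

Let $W\subset P$ be the union of the positive-dimensional fibres of $\psi$, and let $Z$ be an irreducible component of one of them. The Ionescu--Wi\'sniewski inequality \cite[Theorem 1.1]{Wi2} gives
\begin{equation}\label{IW}
\dim Z\geq r-1+\dim P-\dim W.
\end{equation}

Put $a_i=b_i-\tau$. The twisted bundle $E\langle-\tau H\rangle$ is nef, so its Chern classes are numerically nonnegative \cite[Theorem 8.2.1]{La}. As $r\leq n$, all the elementary symmetric functions of the real numbers $a_i$ are nonnegative. Hence $a_i\geq0$ for all $i$. The Grothendieck relation on $P$ reads
\begin{equation}\label{Grothendieck}
\prod_{i=1}^r(D-a_iH)=0.
\end{equation}

\smallskip
\emph{Some $a_i$ is zero.} Suppose not. By \eqref{Grothendieck}, $H^r$ vanishes on every fibre of $\psi$, so the fibres have dimension at most $r-1$. Then $W=P$ by \eqref{IW}, and hence $D^{n+r-1}=0$. But $D^{n+r-1}=h_n(a_1,\dots,a_r)\,H^n>0$, where $h_n$ is the complete homogeneous symmetric polynomial of degree $n$. This is a contradiction.

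Let $k\leq r-1$ be the number of positive $a_i$, and put $\gamma=\prod_{a_i>0}(D-a_iH)$. Then \eqref{Grothendieck} becomes
\begin{equation}\label{gamma}
D^{r-k}\gamma=0.
\end{equation}

\smallskip
\emph{Some fibre of $\psi$ dominates $X$.} Let $W'$ be an irreducible component of $W$, and put $s=\dim\psi(W')$ and $f=\dim W'-s$. By \eqref{IW}, we have $f\geq r-1\geq k$. Moreover $D^{s+1}\cdot W'=0$ and $D^sH^f\cdot W'>0$. If $s\geq r-k$, we may intersect \eqref{gamma} with $D^{s-r+k}H^{f-k}\cdot W'$. This gives $D^sH^f\cdot W'=0$, which is absurd. Therefore
\begin{equation}\label{image}
\dim\psi(W)\leq r-k-1.
\end{equation}

On the other hand, $\psi$ is finite over $Y\setminus\psi(W)$, and $2k+(r-k)\leq n+r-1=\dim P$. By \eqref{gamma} and Lemma \ref{absolute}, the class $\gamma$ vanishes on $P\setminus W$. It has degree one on every linear subspace $\PP^k$ of a fibre of $\pi$, so $W$ meets all these subspaces. Thus $W$ meets each fibre of $\pi$ in dimension at least $r-k-1$, and
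$$\dim W\geq n+r-k-1.$$
By \eqref{image}, some fibre of $\psi$ has a component $Z$ of dimension at least $n$. The map $Z\to X$ is then finite and surjective.

\smallskip
\emph{The bundle $E$ has a split quotient.} We define the slope $\mu$ of a torsion-free sheaf by $c_1=\mathrm{rk}\cdot\mu H$. On the normalisation of $Z$, the pull-back of $E$ has a line bundle quotient of class $\xi\equiv\tau H$. Semistability is preserved by finite pull-back \cite[Lemma 3.2.2]{HL}. So the last Harder--Narasimhan quotient $Q$ of $E$ has slope $\mu\leq\tau$.

Let $m$ be the rank of $Q$. The bundle $\bigwedge^mE\otimes(\det Q)^{-1}$ is nef, and it is ample if $\mu<\tau$. It has a nonzero map to $\oh_X$. This map is surjective, since otherwise it would give a quotient of negative degree on a curve through one of its zeros. Hence $\mu=\tau$. The surjection $\bigwedge^mE\to\det Q$ satisfies the Pl\"ucker equations on a dense open set, and so everywhere. Thus $Q$ is locally free, and we have an exact sequence of vector bundles
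\begin{equation}\label{sequence}
0\longrightarrow E'\longrightarrow E\longrightarrow Q\longrightarrow0.
\end{equation}
Now $Q\langle-\tau H\rangle$ is nef with vanishing first Chern class, so $Q$ pulls back to $\oh(\tau)^{\oplus m}$ on every member. By Proposition \ref{AW}, $Q\cong\mathcal L^{\oplus m}$ with $c_1(\mathcal L)=\tau H$.

\smallskip
\emph{Induction.} We may assume $E'\neq0$. The bundle $E'\otimes\det Q$ is a quotient of $\bigwedge^{m+1}E$. So $E'\langle-\tau H\rangle$ is nef and $E'$ is ample. The class $-(K_X+\det E')$ is nef. We have $c(E')=C(H)$ for a polynomial $C$ of degree at most $r-m$. As $r\leq n$, the identity
$$C(t)(1+\tau t)^m=\prod_{i=1}^r(1+b_it)$$
holds in $\QQ[t]$, so $C$ is a product of rational linear factors. By induction, $E'$ splits. Since $X$ is Fano of Picard number one and $n\geq2$, Kodaira vanishing shows that $H^1$ of every line bundle on $X$ is zero. So the sequence \eqref{sequence} splits, and $E$ splits.
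\end{proof}

\subsection{The classification}\label{classification}

We now drop the standing assumptions on $X$.

\begin{proof}[Proof of Theorem \ref{main}]
$(1)$ The class $-K_X$ is the sum of an ample class and a nef class, so $X$ is Fano. Every bundle on $\PP^1$ splits, so we may assume $n\geq2$. Each rational curve $C\subset X$ satisfies
$$-K_X\cdot C\geq\det E\cdot C\geq r>n/2+1.$$
By Wi\'sniewski's theorem \cite{Wi1}, a Fano $n$-fold of pseudoindex greater than $n/2+1$ has Picard number one. By Mori's theorem (cf. \cite[V.1.6]{Ko}), $X$ has a covering family of rational curves of anticanonical degree $\iota\leq n+1$. This family is unsplit, because $n+1<2r$. So $X$ is as in the Notations.

Let $r+l$ be the degree of $E$ on the members. If $l=0$, then $E$ pulls back to $\oh(1)^{\oplus r}$ on every member, and it splits by Proposition \ref{AW}. If $l\geq1$, then $r\leq\iota-1\leq n$, and Proposition \ref{numerical splitting} applies. In case (a), $E$ splits by Proposition \ref{splitting}. In case (b), $(X,E)$ is one of the pairs in \eqref{rank n}.

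\smallskip
$(2)$ We have just seen that $X$ has Picard number one, and the Picard group of a Fano manifold is torsion-free. So every Mukai pair with $r>n/2+1$ is in the list, by $(1)$. Conversely, the listed pairs are Mukai pairs.

\smallskip
$(3)$ Let $m\geq4$, and let $\mathcal S$ be the tautological subbundle on $Gr(2,m)$. If $n=2m-4$, take
$$X=Gr(2,m),\qquad E=\mathcal S^\vee(1)\oplus\oh(1)^{\oplus m-3}.$$
If $n=2m-5$, take a smooth hyperplane section $X$ of $Gr(2,m)$ and
$$E=\mathcal S^\vee(1)|_X\oplus\oh(1)^{\oplus m-4}.$$
In both cases $(X,E)$ is a Mukai pair of rank $\lfloor n/2\rfloor+1$, and $X$ has index at most $n$. If $E$ were split, then $\mathcal S^\vee|_X$ would split by the Krull--Schmidt theorem. Being globally generated with determinant $\oh(1)$, it would be $\oh\oplus\oh(1)$. This is impossible, because $c_2(\mathcal S^\vee|_X)$ has the same degree as $Gr(2,m-1)$, which is positive.
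\end{proof}

\begin{corollary}
Let $E$ be an ample vector bundle of rank $r$ on a projective $n$-fold $X$. Suppose that a section of $E$ has a smooth zero scheme $Z$ of dimension $n-r$, with $2\leq\dim Z<n/2-1$ and $K_Z\equiv0$. Then $X$ is a Fano manifold of Picard number one, and $Z$ is a complete intersection of $r$ ample divisors.
\end{corollary}

\begin{proof}
By Sommese's Lefschetz theorem \cite[Theorem 7.1.1]{La}, the restriction $H^2(X)\to H^2(Z)$ is injective. So $K_X+\det E\equiv0$ by adjunction, and $(X,E)$ is a Mukai pair with $n/2+1<r<n$. Now apply Theorem \ref{main}, $(2)$.
\end{proof}

\begin{remark}
For $r>n/2+1$, Theorem \ref{main} determines the bundles completely, and it shows that the manifolds which occur are exactly the Fano manifolds of index at least $r$. We do not address the classification of these manifolds when the index is at most $n-3$. We also do not know the full list of non-split Mukai pairs of the borderline rank $\lfloor n/2\rfloor+1$ for $n\geq7$.
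\end{remark}

\end{document}
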